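\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SN}{\mathbb{S}^{N-1}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\D}{\mathcal{D}^{s,2}(\R^N)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[Fractional equations with rough critical potentials]{Local asymptotics and unique continuation for fractional elliptic equations with rough critical potentials}
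\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractional Laplacian, Hardy potential, Carleman inequality, unique continuation, Kato class}

\begin{abstract}
We determine the behavior at the origin of solutions to fractional elliptic equations with a Hardy potential and a measurable, scaling critical perturbation in a Fefferman--Phong class. We also prove strong unique continuation and unique continuation from sets of positive measure, for all $s\in(0,1)$. If $N<2+2s$, the perturbation only has to be small in the sense of quadratic forms. This is false for $N\geq6$: we construct a real potential in the Kato class with a nontrivial solution vanishing to infinite order. The construction also works for the Laplacian when $N\geq7$.
\end{abstract}

\maketitle

\section{Introduction}

We study how solutions of
\begin{equation}\label{eq:main}
\Ds u-\frac{\lambda}{|x|^{2s}}u=h(x)u+f(x,u)\quad\text{in }\Omega
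\end{equation}
behave near the origin when $h$ and $f$ have no regularity. Here $\Omega\subset\R^N$ is open and contains $0$, functions may be complex valued, and
\begin{gather}
s\in(0,1),\qquad N>2s,\qquad \lambda<\Lambda_{N,s}:=4^s\,\frac{\Gamma^2(\frac{N+2s}4)}{\Gamma^2(\frac{N-2s}4)},\label{eq:hyp}\\
|f(x,z)|\leq C_f\big(|z|+|z|^{2^*-1}\big),\qquad 2^*=\tfrac{2N}{N-2s}.\label{eq:hypf}
\end{gather}
The space $\D$ is the completion of $C_c^\infty(\R^N)$ in the norm $\|(-\Delta)^{s/2}u\|_{L^2}$. A solution is a function $u\in\D$ for which the right hand side is locally integrable in $\Omega\setminus\{0\}$ and the equation holds there in the sense of distributions.

Fall and Felli \cite[Theorem 1.1]{FF} proved that nontrivial solutions of \eqref{eq:main} are asymptotically homogeneous. They assumed that $h$ and $f$ are of class $C^1$, that $|h|+|x\cdot\nabla h|\leq C|x|^{-2s+\e}$, and that the derivatives of $f$ satisfy suitable bounds. We replace these assumptions by scale invariant integral conditions. Set
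\[
[V]_1=\sup_{\|\varphi\|_{\D}\leq1}\int|V||\varphi|^2\,dx,\qquad
[V]_q=\sup_{x\in\R^N,\ \rho>0}\rho^{2s-\frac Nq}\|V\|_{L^q(B_\rho(x))}\quad\text{for }1<q\leq\tfrac N{2s}.
\]
The Fefferman--Phong inequality \cite[Theorem 1]{SW} states that $[V]_1\leq C[V]_q$. Testing with bump functions gives $\|V\|_{L^1(B_\rho(x))}\leq C[V]_1\rho^{N-2s}$. We write $V_r=V\one_{B_r\setminus B_{r/2}}$ and fix an exponent $q$ with
\begin{equation}\label{eq:q}
1\leq q\leq\frac N{2s},\qquad q>\frac{N-2}{2s}.
\end{equation}
In particular $q=1$ is allowed when $N<2+2s$.

To describe the limit profiles, put $\nu=\frac{N-2s}2$, let $\mathcal Y_\ell$ be the space of spherical harmonics of degree $\ell$ on $\SN$ (with $\ell\in\{0,1\}$ if $N=1$), and define
\[
\Phi_\ell(\zeta)=4^s\,\frac{\Gamma(\frac{\ell+\nu+\zeta}2+s)\,\Gamma(\frac{\ell+\nu-\zeta}2+s)}{\Gamma(\frac{\ell+\nu+\zeta}2)\,\Gamma(\frac{\ell+\nu-\zeta}2)},\qquad
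E_\zeta=\bigoplus_{\ell:\ \Phi_\ell(\zeta)=\lambda}\mathcal Y_\ell,\qquad
\Sigma_\lambda=\{\zeta>0:E_\zeta\neq\{0\}\}.
\]
The set $\Sigma_\lambda$ is discrete and each $E_\zeta$ is finite dimensional. These are the exponents and profiles of \cite{FF}; see Remark \ref{r:spectrum}. For $\lambda=0$ we have $\Sigma_0=\{\nu,\nu+1,\dots\}$, and $|x|^kE_{\nu+k}$ is the space of homogeneous polynomials of degree $k$.

Our main result is the following.

\begin{Theorem}\label{t:asym}
Assume \eqref{eq:hyp}, \eqref{eq:hypf}, \eqref{eq:q} and $\lim_{r\to0}[h_r]_q=0$. Let $u\not\equiv0$ solve \eqref{eq:main}. Then there exist $\zeta\in\Sigma_\lambda$ and, for small $r$, functions $\psi_r\in E_\zeta\setminus\{0\}$ such that, with $\gamma=\zeta-\nu$,
\[
\frac{r^{-\gamma}u(rx)-|x|^\gamma\psi_r(x/|x|)}{\|\psi_r\|}\to0\quad\text{in }H^s_{\rm loc}(\R^N),\qquad
\frac{\log\|\psi_r\|}{\log r}\to0\qquad\text{as }r\to0^+.
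\]
If moreover
\begin{equation}\label{eq:dini}
\sum_{j\geq j_0}[h_{2^{-j}}]_1<\infty\quad\text{for some }j_0,
\end{equation}
then there is $\psi\in E_\zeta\setminus\{0\}$ such that $r^{-\gamma}u(rx)\to|x|^\gamma\psi(x/|x|)$ in $H^s_{\rm loc}(\R^N)$.
\end{Theorem}

The first part applies to every $h\in L^{N/2s}_{\rm loc}$. The second applies whenever $|h|\leq\omega(|x|)|x|^{-2s}$ with $\omega$ nondecreasing and $\int_0\omega(r)\frac{dr}r<\infty$, and this Dini condition is sharp (Remark \ref{r:dini}). The convergence in \cite{FF} takes place in $C^{1,\alpha}_{\rm loc}$ away from $0$. A weaker topology is unavoidable here, because solutions need not be locally bounded.

The proof rests on the following strong unique continuation property.

\begin{Theorem}\label{t:sucp}
Let $s\in(0,1)$, $N>2s$, and assume \eqref{eq:q}. There is $\e_0=\e_0(N,s,q)>0$ with the following property. Let $u$ solve $\Ds u=(V'+V'')u$ in $\Omega$, where
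\[
|V'(x)|\leq M|x|^{-2s}\ \text{ for some }M<\infty,\qquad\limsup_{r\to0}\,[V''_r]_q<\e_0.
\]
If $\int_{B_r}|u|^2=O(r^n)$ as $r\to0$ for every $n$, then $u\equiv0$ in $\R^N$.
\end{Theorem}

In turn, Theorem \ref{t:asym} gives unique continuation from sets of positive measure.

\begin{Theorem}\label{t:mucp}
Let $s\in(0,1)$, $N>2s$, and assume \eqref{eq:q}. Let $u$ solve $\Ds u=Vu$ in $\Omega$. If $x_0\in\Omega$ is a density point of $\{u=0\}$ and $[V(x_0+\cdot)_r]_q\to0$ as $r\to0$, then $u\equiv0$. In particular, under \eqref{eq:hypf}, a solution of \eqref{eq:main} with $h\in L^{N/2s}_{\rm loc}(\Omega)$ which vanishes on a subset of $\Omega$ of positive measure is trivial.
\end{Theorem}

The natural variational hypothesis in these results would be $q=1$, that is, smallness in the sense of forms. The theorems above show that it suffices if $N<2+2s$. It does not suffice in high dimensions, even for real potentials.

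\begin{Theorem}\label{t:counter}
Let $s\in(0,1)$ and $N\geq6$, or let $s=1$ and $N\geq7$. There exist a ball $\Omega$ centered at $0$, a real potential $V$ with $|V(x)|\leq C|x|^{-2s}\big|\log|x|\big|^{s}$ and
\begin{equation}\label{eq:kato}
\lim_{r\to0}\ \sup_{x\in\R^N}\int_{B_r}\frac{|V(y)|}{|x-y|^{N-2s}}\,dy=0,
\end{equation}
and a real solution $u\not\equiv0$ of $\Ds u=Vu$ in $\Omega$ such that $u(x)=O(|x|^n)$ as $x\to0$ for every $n$. Given $p$ with $1<p<\frac{N-2}4$, one can also arrange that $[V_r]_p\to0$.
\end{Theorem}

This potential belongs to the Kato class and to every Lebesgue space with exponent below $N/2s$. By Schur's test, \eqref{eq:kato} implies $[V\one_{B_r}]_1\to0$. We do not decide whether $q=1$ suffices for $2+2s\leq N\leq5$, nor what happens for $\frac{N-2}4\leq q\leq\frac{N-2}{2s}$.

Several authors have extended the unique continuation results of \cite{FF}. R\"uland \cite{R} introduced Carleman estimates for the extension problem. In this way Garc\'ia-Ferrero and R\"uland \cite[Theorem 1]{GR} treated $|V|\leq M|x|^{-2s}$ for $s>\frac12$, the same bound with small $M$ for $s=\frac12$, and $|V|\leq M|x|^{-2s+\e}$ for $\frac14<s<\frac12$. Recently Prasad \cite{P} proved strong unique continuation for $V\in L^{N/2s}_{\rm loc}$, $N\geq3$ and all $s\in(0,1)$, building on Jerison and Kenig \cite{JK}. Theorem \ref{t:sucp} contains Prasad's theorem and allows arbitrary $M$ for every $s$. It also allows small potentials in $L^{N/2s,\infty}$, and potentials outside that space such as $\e\dist(x,\R e_1)^{-2s}$ for $N\geq3$. Weak unique continuation in Morrey classes was studied by Seo \cite{Seo}. Unique continuation from sets of positive measure was proved for bounded $V$ and $s\geq\frac14$ in \cite[Theorem 3]{GRSU}; see also \cite[Theorem 4]{GR}. We know of no earlier version of Theorem \ref{t:asym} for nondifferentiable perturbations, or of Theorem \ref{t:mucp} for general $V\in L^{N/2s}_{\rm loc}$.

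For the Laplacian, Fefferman--Phong classes were treated by Chanillo and Sawyer \cite{CS} and by Wolff \cite{W}, whose range of exponents is the model for \eqref{eq:q}. Simon \cite{Si} raised the question of unique continuation in the Kato class, and Sawyer \cite{Sa} settled it in dimension at most three. See \cite{KS} for form bounded potentials. The case $s=1$ of Theorem \ref{t:counter} answers the strong form of Simon's question in the negative for $N\geq7$. It says nothing about solutions vanishing on an open set.

Let us outline the arguments. We use neither the extension problem nor a frequency function. In logarithmic coordinates $\Ds$ is the multiplier $\Phi_\ell$, and on the lines $\Re\zeta=k+\nu+\frac12$ it is bounded below by a weight which degenerates only near $\ell=k$. We control the potential by this weight, decomposing dyadically around $\ell=k$ as Jerison \cite{J} did for $s=1$. The asymptotics then follow by shifting contours, in the manner of Kondrat'ev \cite{K}. For Theorem \ref{t:counter} we prescribe $\Ds u$ with all moments equal to zero and define $V=\Ds u/u$. The source sits on sparse lattices, which produce a large response because spheres contain many lattice points. This mechanism comes from the counterexamples to weighted Fourier extension estimates of Luc\`a and Rogers \cite{LR}, which were inspired by \cite{BBCRV}.

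\section{Preliminaries and notations}

Constants $c,C>0$ may change from line to line. We write $\vartheta$ for the geodesic distance between $\theta,\theta'\in\SN$ and $\Pi_\ell$ for the projection onto $\mathcal Y_\ell$. We set $\tau_k=k+\nu+\frac12$. The Gegenbauer polynomials satisfy, for $\alpha>0$,
\begin{equation}\label{eq:geg}
|C_j^\alpha(\cos\vartheta)|\leq C(1+j)^{2\alpha-1}(1+j\sin\vartheta)^{-\alpha},
\end{equation}
see \cite[Theorem 7.32.2]{Sz}.

\subsection{Separation of variables}
To a function $u$ and a potential $V$ we associate
\[
v(t,\theta)=e^{-\nu t}u(e^{-t}\theta),\qquad W(t,\theta)=e^{-2st}V(e^{-t}\theta)
\]
on the cylinder $\R\times\SN$. The origin corresponds to $t=+\infty$, and $\int|V||u|^2dx=\int|W||v|^2dt\,d\theta$. The equation $\Ds u=Vu$ becomes $Pv=Wv$. In terms of $\widehat v_\ell(\zeta)=\int e^{\zeta t}\Pi_\ell v\,dt$, the operator $P$ is multiplication by $\Phi_\ell(\zeta)$ on the line $\zeta=i\xi$; see \cite{Y}.

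\begin{Lemma}\label{l:symbol}
{\rm(i)} We have $\Phi_\ell(i\xi)\asymp(1+\ell+|\xi|)^{2s}$. If $\Re\zeta\geq0$ and $|\zeta-\ell-\nu-2j|\geq\frac12$ for all integers $j\geq0$, then
\[
|\Phi_\ell(\zeta)|\geq c\,(1+|\ell+\nu+\zeta|)^s(1+|\ell+\nu-\zeta|)^s.
\]
{\rm(ii)} If $\lambda<\Lambda_{N,s}$, the roots of $\Phi_\ell(\zeta)=\lambda$ are real, nonzero and simple. Any bounded set contains roots for only finitely many $\ell$.
\end{Lemma}

\begin{proof}
By Stirling's formula and the reflection formula, $|\Gamma(z+s)/\Gamma(z)|\geq c(1+|z|)^s$ when $z$ stays at a fixed distance from $\{0,-1,\dots\}$. The two sides are comparable for $\Re z\geq\nu/2$. This gives (i) and the last claim of (ii). Next,
\[
\Phi_\ell(\zeta)=\Phi_\ell(0)\prod_{j\geq0}\frac{1-\zeta^2/\alpha_j}{1-\zeta^2/\beta_j},\qquad\alpha_j=(\ell+\nu+2j)^2,\quad\beta_j=(\ell+\nu+2j+2s)^2.
\]
The intervals $[\alpha_j,\beta_j]$ are disjoint, so $\arg\Phi_\ell\in(-\pi,0)$ when $\Im\zeta^2>0$. Hence, as a function of $\zeta^2$, $\Phi_\ell$ takes real values only on the real axis and has nonzero derivative there. For $\zeta^2\leq0$ we have $\Phi_\ell(\zeta)\geq\Phi_\ell(0)\geq\Phi_0(0)=\Lambda_{N,s}>\lambda$.
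\end{proof}

\begin{remark}\label{r:spectrum}
In \cite{FF} the profiles are given by an eigenvalue problem on the half sphere $\{(\theta_1,\theta')\in\mathbb S^N:\theta_1>0\}$, with eigenvalues $\mu_k(\lambda)$. For the eigenvalue $\zeta^2-\nu^2$, the separated solutions are
\[
Y(\theta')\,{}_2F_1\big(\tfrac{\ell+\nu-\zeta}2,\tfrac{\ell+\nu+\zeta}2;\ell+\tfrac N2;|\theta'|^2\big),
\]
with $Y$ a solid harmonic of degree $\ell$. By the connection formula at $1$, the boundary condition reads $\Phi_\ell(\zeta)=\lambda$. Thus $\Sigma_\lambda=\{\sqrt{\nu^2+\mu_k(\lambda)}\}$, and $E_\zeta$ consists of the boundary traces of the eigenfunctions. We shall not use this fact.
\end{remark}

\subsection{Weighted spaces}
Let $\cH^{\pm s}$ be the Sobolev spaces of the cylinder, with squared norms $\sum_\ell\int(1+\ell+|\xi|)^{\pm2s}\|\widehat v_\ell(i\xi)\|^2d\xi$, and let $\cH^{\pm s}_\tau=e^{-\tau t}\cH^{\pm s}$. The map $u\mapsto v$ is an isomorphism from $\D$ onto $\cH^s$.

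\begin{Lemma}\label{l:green}
For $\tau\in[0,\infty)\setminus\Sigma_\lambda$, the multiplier $(\Phi_\ell-\lambda)^{-1}$ on the line $\Re\zeta=\tau$ defines a bounded operator $\cG_\tau:\cH^{-s}_\tau\to\cH^s_\tau$. If $\tau<\tau'$ are two such numbers and $g\in\cH^{-s}_\tau\cap\cH^{-s}_{\tau'}$, then
\begin{equation}\label{eq:residue}
\cG_\tau g=\cG_{\tau'}g+\sum_{\zeta\in\Sigma_\lambda\cap(\tau,\tau')}e^{-\zeta t}R_\zeta g,\qquad
R_\zeta g=-\sum_{\ell:\ \Phi_\ell(\zeta)=\lambda}\frac{\widehat g_\ell(\zeta)}{\Phi_\ell'(\zeta)}\in E_\zeta.
\end{equation}
If $v\in\cH^s\cap\cH^s_\tau$ and $g=(P-\lambda)v\in\cH^{-s}_\tau$, then $v=\cG_\tau g$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l:symbol}, the multiplier is $O((1+\ell+|\Im\zeta|)^{-2s})$ in vertical strips, away from its simple poles. This gives boundedness, and \eqref{eq:residue} follows from the residue theorem and density. In the last statement, $v=\cG_0g$, so $v-\cG_\tau g$ is a finite sum of exponentials. This sum lies in $\cH^s_\tau$ and therefore vanishes.
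\end{proof}

Fix $\eta\in C_c^\infty(-1,1)$ such that the translates $\eta_j(t)=\eta(t-j)$ satisfy $\sum_{j\in\Z}\eta_j^2=1$. Then $\|\phi\|_{\cH^s}^2\asymp\sum_j\|\eta_j\phi\|^2_{\cH^s}$. With $\omega_j=[V\one_{\{e^{-j-1}<|x|<e^{-j+1}\}}]_1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:form}
\|\eta_j^2W\phi\|_{\cH^{-s}}\leq C\omega_j\|\eta_j\phi\|_{\cH^s},\qquad
\|W\one_{\{t>T\}}\phi\|_{\cH^{-s}_\tau}\leq C\sup_{j>T-1}\omega_j\,\|\phi\|_{\cH^s_\tau}.
\end{equation}
Suppose that $\omega_j$ is bounded as $j\to+\infty$ and that $\Ds u-\lambda|x|^{-2s}u=Vu$ near $0$. Then, for every large $T$,
\begin{equation}\label{eq:cyl}
(P-\lambda)v=W\one_{\{t>T\}}v+g_T,\qquad
\|g_T\|_{\cH^{-s}_\tau}\leq C_T(1+\tau)e^{\tau(T+1)}\quad\text{for all }\tau\geq0.
\end{equation}
Indeed, $g_T$ belongs to $\cH^{-s}$ and is supported in $\{t\leq T\}$.

\section{A Carleman type inequality and strong unique continuation}

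For integers $k\geq8$ let
\[
w_k(\xi,\ell)=(k+\ell+|\xi|)^s(1+|\ell-k|+|\xi|)^s,\qquad
\|\phi\|_k^2=\sum_\ell\int w_k(\xi,\ell)\|\widehat\phi_\ell(i\xi)\|^2d\xi,
\]
and let $\|\cdot\|_{k,*}$ be the dual norm. Lemma \ref{l:symbol}(i) gives $|\Phi_\ell(\tau_k+i\xi)|\geq c\,w_k(\xi,\ell)$. Hence, if $v\in\cH^s\cap\cH^s_{\tau_k}$ and $Pv\in\cH^{-s}_{\tau_k}$, Lemma \ref{l:green} with $\lambda=0$ yields
\begin{equation}\label{eq:carleman}
\|e^{\tau_kt}v\|_k\leq C\|e^{\tau_kt}Pv\|_{k,*}
\end{equation}
with $C$ independent of $k$. The main point is that $\|\cdot\|_k$ controls the potential uniformly in $k$.

\begin{Lemma}\label{l:key}
Assume \eqref{eq:q} and $\sup_{r>0}[V_r]_q\leq\delta$. Then $\int|W||\phi|^2\leq C\delta\|\phi\|_k^2$ for all $k\geq8$, with $C=C(N,s,q)$.
\end{Lemma}

\begin{proof}
Write $\phi=\phi_\infty+\sum_\mu\phi_\mu$, where $\mu$ runs over the powers of two in $[1,k/2]$ and $\phi_\mu$ has spectrum in $\{\mu/2<1+|\ell-k|+|\xi|\leq\mu\}$. On the spectrum of $\phi_\infty$ we have $w_k\geq c(1+\ell+|\xi|)^{2s}$, so \eqref{eq:form} handles this term. If $N=1$ there are no other terms. Let $N\geq2$. Since $w_k\geq c(\mu k)^s$ on the spectrum of $\phi_\mu$, it suffices to show that, for some $\e>0$,
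\begin{equation}\label{eq:band}
\int|W||\phi_\mu|^2\leq C\delta\,(\mu k)^s(\mu/k)^\e\,\|\phi_\mu\|_{L^2}^2.
\end{equation}

Take an even Schwartz function $\chi\geq0$ with $\chi\geq1$ on $[-N-1,N+1]$ and with Fourier transform supported in $[-1,1]$. Put
\[
m(x)=\chi\big(\tfrac{x-k}\mu\big)+\chi\big(\tfrac{x+k}\mu\big),\qquad Q=\chi(-i\partial_t/\mu)\,m\big(\sqrt{-\Delta_{\SN}}\big).
\]
Then $Q\geq0$, and $Q\geq1$ on the spectrum of $\phi_\mu$. So it is enough to bound $|W|^{1/2}Q|W|^{1/2}$ on $L^2$. We use three properties of $Q$.

First, by finite speed of propagation, its kernel is supported in $\{|t-t'|\leq1/\mu,\ \vartheta\leq1/\mu\}$. Second, by \eqref{eq:geg} the kernel of $\Pi_\ell$ is at most $C(1+\ell)^{N-2}(1+\ell\vartheta)^{-\frac{N-2}2}$ for $\vartheta\leq1$ (this is trivial for $N=2$). Summing in $\ell$, we find that the kernel of $Q$ is at most
\[
C\mu^2k^{N-2}(1+k\vartheta)^{-\frac{N-2}2}.
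\]
Third, $\int_B|Y|^2\leq C\rho\|Y\|^2_{L^2}$ for every $Y\in\mathcal Y_\ell$ and every cap $B$ of radius $\rho$. This is \cite[(4.1)]{So} when $N\geq3$ and $\rho\geq1/\ell$, and otherwise it follows from the sup norm bound. Summing in $\ell$ and using $Q\geq0$, we get $\|\one_BQ\one_{B'}\|_{L^2\to L^2}\leq C\mu\rho$ for any two such caps.

Now take a Whitney decomposition of $\SN\times\SN$ relative to the diagonal, stopped at the scale $1/k$. It consists of products $B\times B'$ of cells of dyadic diameter $\rho\gtrsim1/k$, with $\dist(B,B')\gtrsim\rho$ unless $\rho\asymp1/k$. At each scale, a cell occurs in boundedly many products. Only the scales $\rho\lesssim1/\mu$ meet the support of the kernel. Divide $\R$ into intervals $I$ of length $1/\mu$; only equal or adjacent intervals interact. The operator $\one_{I\times B}Q\one_{I'\times B'}$ has norm at most $C\mu\rho$ on $L^2$, and at most $C\mu^2(k/\rho)^{\frac{N-2}2}$ from $L^1$ to $L^\infty$. By interpolation, its norm from $L^{2q/(q+1)}$ to $L^{2q/(q-1)}$ is at most
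\[
C(\mu\rho)^{1-\frac1q}\mu^{\frac2q}(k/\rho)^\alpha,\qquad\alpha=\tfrac{N-2}{2q}<s.
\]
Covering $I\times B$ by $C/(\mu\rho)$ balls of radius $\rho$ gives $\|W\|_{L^q(I\times B)}\leq C\delta(\mu\rho)^{-1/q}\rho^{N/q-2s}$. By H\"older's inequality and bounded overlap, the scale $\rho$ contributes to the norm of $|W|^{1/2}Q|W|^{1/2}$ at most
\[
C\delta\,\mu\,k^\alpha\rho^{1+\alpha-2s}=C\delta\,(\mu k)^s\,(\mu\rho)^{1-s}(k\rho)^{\alpha-s}.
\]
Summing over dyadic $1/k\lesssim\rho\lesssim1/\mu$ gives \eqref{eq:band} with $\e=\frac12\min\{1-s,s-\alpha\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sucp}]
Let $V=V'+V''$. We first show that $v\in\cH^s_\tau$ for all $\tau\geq0$. Let $j$ be large and $r=e^{-j}$, and regard $\eta_j$ as a function of $x$, supported in $B_{3r}$. Testing the equation with $\eta_j^2u$ gives
\[
\|\eta_ju\|^2_{\D}=\Re\int V\eta_j^2|u|^2+c\iint\frac{(\eta_j(x)-\eta_j(y))^2\,\Re\big(u(x)\overline{u(y)}\big)}{|x-y|^{N+2s}}\,dx\,dy.
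\]
The term containing $V''$ is absorbed if $\e_0$ is small. In the double integral, $x$ or $y$ lies in $B_{3r}$, and the kernel is dominated by a function of $x-y$ with $L^1$ norm $Cr^{-2s}$. Thus
\[
\|\eta_ju\|^2_{\D}\leq Cr^{-2s}\Big(M\|u\|^2_{L^2(B_{3r})}+\|u\|_{L^{2^*}(\R^N)}\|u\|_{L^{(2^*)'}(B_{3r})}\Big).
\]
Since $(2^*)'<2$, the right hand side is $O(r^n)$ for every $n$, which proves the claim.

Now fix $T$ large and use \eqref{eq:cyl} with $\lambda=0$. Lemma \ref{l:key} and the bound $w_k\geq k^s$ give
\[
\|W\one_{\{t>T\}}\phi\|_{k,*}\leq C(\e_0+Mk^{-s})\|\phi\|_k.
\]
For $\e_0$ small and $k$ large, this term is absorbed in \eqref{eq:carleman}. Since $w_k\geq ck^{-s}(1+\ell+|\xi|)^{2s}$, we obtain
\[
\|e^{\tau_kt}v\|_{L^2}\leq C\|e^{\tau_kt}g_T\|_{k,*}\leq C_T\,k^2e^{\tau_k(T+1)}.
\]
Letting $k\to\infty$, we find that $v$, and hence $Pv$, vanishes for $t>T+1$.

Finally, $\widehat v_\ell$ and $\widehat{(Pv)}_\ell=\Phi_\ell\widehat v_\ell$ are holomorphic in $\Re\zeta>0$. So $\widehat v_\ell$ vanishes at the poles $\ell+\nu+2s+2j$, $j\geq0$, of $\Phi_\ell$. The function $e^{-(T+1)\zeta}\widehat v_\ell(\zeta)$ is bounded in $\Re\zeta\geq1$, and these zeros violate the Blaschke condition. Hence $\widehat v_\ell\equiv0$ for every $\ell$.
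\end{proof}

\section{The blow-up argument}

In this section $u$ is as in Theorem \ref{t:asym}. We set $V=h+f(x,u)/u$, where the quotient is zero on $\{u=0\}$, and $g=(P-\lambda)v$. By \eqref{eq:hypf},
\begin{equation}\label{eq:nonlin}
[(f/u)_r]_1\leq C[(f/u)_r]_q\leq C\|f/u\|_{L^{N/2s}(B_r)}\leq C\big(r^{2s}+\|u\|_{L^{2^*}(B_r)}^{2^*-2}\big).
\end{equation}
Hence $[V_r]_q\to0$ and $\omega_j\to0$, and \eqref{eq:cyl} holds.

\begin{Lemma}\label{l:order}
The number $\zeta=\sup\{\tau\geq0:v\in\cH^s_\tau\}$ is finite and belongs to $\Sigma_\lambda$.
\end{Lemma}

\begin{proof}
It is finite by Theorem \ref{t:sucp}, applied with $V'=\lambda|x|^{-2s}$ and $V''=V$. If $\zeta\notin\Sigma_\lambda$, choose $0\leq\tau\leq\zeta<\tau'$ with $v\in\cH^s_\tau$ and $[\tau,\tau']\cap\Sigma_\lambda=\emptyset$. By \eqref{eq:form}, for large $T$ the operators $\cG_\tau W\one_{\{t>T\}}$ and $\cG_{\tau'}W\one_{\{t>T\}}$ have norm at most $\frac12$ on $\cH^s_\tau$ and $\cH^s_{\tau'}$ respectively. Lemma \ref{l:green} and \eqref{eq:cyl} give
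\[
v=\sum_{n\geq0}(\cG_\tau W\one_{\{t>T\}})^n\cG_\tau g_T.
\]
By \eqref{eq:residue}, $\cG_\tau$ may be replaced by $\cG_{\tau'}$ in every term. Thus $v\in\cH^s_{\tau'}$, a contradiction.
\end{proof}

Fix $\e\in(0,\zeta)$ such that $[\zeta-\e,\zeta+\e]\cap\Sigma_\lambda=\{\zeta\}$, and put
\[
n_j=e^{\zeta j}\|\eta_jv\|_{\cH^s},\qquad d_j=e^{\zeta j}\|\eta_j^2g\|_{\cH^{-s}},\qquad A_i=\sum_{j\leq i}R_\zeta(\eta_j^2g)\in E_\zeta.
\]
We have $\|A_j-A_{j-1}\|\leq Cd_j$ and $n_j+d_j\leq Ce^{\zeta j}$, so the series defining $A_i$ converges. By \eqref{eq:form}, $d_j\leq C\omega_jn_j$ for large $j$.

\begin{Lemma}\label{l:blowup}
For large $i$ we have $A_i\neq0$ and $n_j\leq Ce^{\e|i-j|/2}\|A_i\|$ for all $j\in\Z$. Moreover,
\[
\|A_i-A_{i-1}\|\leq C\omega_i\|A_i\|,\qquad e^{\zeta i}\|\eta_i(v-e^{-\zeta t}A_i)\|_{\cH^s}=o(\|A_i\|)\quad\text{as }i\to\infty.
\]
\end{Lemma}

\begin{proof}
By Lemma \ref{l:green}, $v=\sum_j\cG_{\zeta-\e}(\eta_j^2g)$. Applying \eqref{eq:residue} to the terms with $j\leq i$ gives
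\[
v-e^{-\zeta t}A_i=\sum_{j\leq i}\cG_{\zeta+\e}(\eta_j^2g)+\sum_{j>i}\cG_{\zeta-\e}(\eta_j^2g).
\]
The boundedness of $\cG_\tau$ implies $\|\eta_i\cG_\tau(\eta_j^2g)\|_{\cH^s}\leq Ce^{-\tau(i-j)}\|\eta_j^2g\|_{\cH^{-s}}$. Therefore
\begin{equation}\label{eq:Di}
e^{\zeta i}\|\eta_i(v-e^{-\zeta t}A_i)\|_{\cH^s}\leq CD_i,\qquad D_i:=\sum_je^{-\e|i-j|}d_j.
\end{equation}

Let $\cN_i=\sup_je^{-\e|i-j|/2}n_j$. This is finite because $v\in\cH^s_{\zeta-\e/4}$, and $\cN_j\leq e^{\e|i-j|/2}\cN_i$. Since $v\notin\cH^s_{\zeta+\e/4}$, we also have
\begin{equation}\label{eq:grow}
e^{\e i/2}\cN_i\geq\max_{j\leq i}e^{\e j/2}n_j\to\infty.
\end{equation}
For large $J$ and $i\geq J$ we have $D_i\leq C_Je^{-\e i}+C\cN_i\sup_{j\geq J}\omega_j$. Hence $D_i=o(\cN_i)$.

Given $\delta>0$, choose $J$ such that $D_l\leq\delta\cN_l$ for $l\geq J$. For $i,j\geq J$, \eqref{eq:Di} and the bound $\|A_l-A_{l-1}\|\leq CD_l$ give
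\[
n_j\leq C\|A_j\|+CD_j\leq C\|A_i\|+C\sum_{l=\min(i,j)}^{\max(i,j)}D_l\leq C\|A_i\|+C\delta e^{\e|i-j|/2}\cN_i.
\]
By \eqref{eq:grow}, the indices $j<J$ contribute only $O(e^{-\e i/2})=o(\cN_i)$ to the supremum defining $\cN_i$. Taking $\delta$ small, we conclude that $\cN_i\leq C\|A_i\|$ for large $i$. All the assertions now follow from \eqref{eq:Di} and $d_i\leq C\omega_in_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:asym}]
Let $\psi_r=A_i$ with $i=\lfloor\log\frac1r\rfloor$. By Lemma \ref{l:blowup}, $\|A_i-A_{i-1}\|=o(\|A_i\|)$, so $\log\|A_i\|=o(i)$. The same lemma shows that
\[
\|A_i\|^{-1}e^{\zeta i}\|\eta_{i+j}(v-e^{-\zeta t}A_i)\|_{\cH^s}
\]
tends to zero for each fixed $j$, and is at most $Ce^{-(\zeta-\e/2)j}$ for $j\geq0$. Hence its sum over $j\geq-J$ tends to zero for every $J$. In the variable $x$, this is the stated convergence in $H^s_{\rm loc}(\R^N)$.

Assume now \eqref{eq:dini}. Since $v\in\cH^s_{\zeta/2}$, we have $\|u\|_{L^{2^*}(B_r)}=O(r^{\zeta/2})$. So \eqref{eq:nonlin} gives $\sum_{j\geq J}\omega_j<\infty$ for large $J$. The inequality $\|A_i-A_{i-1}\|\leq C\omega_i\|A_i\|$ then shows that $\|A_i\|$ stays between two positive constants and that $A_i$ converges.
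\end{proof}

\begin{remark}\label{r:dini}
Let $\lambda=0$, $f=0$ and $h=\omega(|x|)|x|^{-2s}\one_{B_1}$, where $\omega\geq0$ is nondecreasing, $\omega(0^+)=0$, $\omega(1)<\Lambda_{N,s}$ and $\int_0\omega(r)\frac{dr}r=\infty$. Take a nonzero $g\geq0$ in $C_c^\infty(\R^N\setminus\overline{B_1})$. By Hardy's inequality, the Neumann series for $u=(-\Delta)^{-s}(hu+g)$ converges in $\D$. It gives a solution in $B_1$ with $u\geq c>0$ there. Then
\[
u(x)\geq c\int_{B_1}h(y)|x-y|^{2s-N}dy\to\infty\quad\text{as }x\to0.
\]
Since the possible exponents $\gamma$ are nonnegative, the second conclusion of Theorem \ref{t:asym} fails. Thus the Dini condition cannot be replaced by any weaker modulus.
\end{remark}

\section{Proof of Theorem \ref{t:mucp}}

Translate $x_0$ to the origin and suppose that $u\not\equiv0$. Apply Theorem \ref{t:asym} with $\lambda=0$, $f=0$ and $h=V$. Along a sequence $r\to0$, the functions $r^{-\gamma}u(r\,\cdot)/\|\psi_r\|$ converge in $L^2(B_1)$ to a nonzero polynomial. But they vanish outside subsets of $B_1$ whose measure tends to zero, a contradiction.

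For the last assertion, choose a density point $x_0\neq0$. Near $x_0$, the potential $\lambda|x|^{-2s}+h+f(x,u)/u$ belongs to $L^{N/2s}$, so the first assertion applies.\qed

\section{Proof of Theorem \ref{t:counter}}

Put $d=N-2$. The hypotheses say that $d\geq4$ and $d>2+2s$; in particular $\nu>2$. Let $p$ be the exponent in the statement, or $p=1$ if none is given. On the cylinder, the Riesz potential $P^{-1}$ is convolution with
\[
K(\sigma,\vartheta)=c_{N,s}(2\cosh\sigma-2\cos\vartheta)^{-\nu}=\sum_{j\geq0}Z_j(\vartheta)e^{-(j+\nu)|\sigma|},\qquad Z_j=c_{N,s}C_j^\nu(\cos\vartheta),
\]
where $\sigma=t-t'$. We shall construct a real source $g$ such that $v=K*g$ decays faster than any exponential and $g/v$ is small in the required sense.

\subsection{A sparse set with a large response}
By the Mehler--Heine formula \cite[Theorem 8.1.1]{Sz}, if $k\vartheta_k\to|w|$ with $w\in\R^{N-1}$, then
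\[
k^{1-2\nu}Z_k(\vartheta_k)\to\cJ_0(w):=c|w|^{\frac12-\nu}J_{\nu-\frac12}(|w|)=c'\int_{\R^{N-1}}(1-|\xi|^2)_+^{-s}e^{i\xi\cdot w}d\xi.
\]
Write $w=(x,z)\in\R\times\R^d$ and set
\[
\cJ(z)=\int_\R\cJ_0(x,z)\cos\tfrac x2\,dx=c\int_{\R^d}\big(\tfrac34-|\xi|^2\big)_+^{-s}e^{i\xi\cdot z}d\xi.
\]
For $s=1$, the densities in these two formulas are replaced by the surface measures of the corresponding spheres. Nothing else changes in this section.

\begin{Lemma}\label{l:profile}
For every $M>0$ there is a measurable $b:\R^d\to[0,1]$ such that $S=\{b>0\}$ is bounded and has positive measure, $\cJ*b\geq M$ on $S$, and
\begin{equation}\label{eq:sparse}
\int_S|z-z'|^{2s-d}dz'\leq C,\qquad|S\cap B_\rho(z)|\leq C\rho^{d-2sp}\qquad\text{for all }z\in\R^d,\ \rho>0,
\end{equation}
with $C$ independent of $M$.
\end{Lemma}

\begin{proof}
For a large integer $n$ let $L=4\pi\sqrt{n/3}$ and $R=L^{d/(2sp)}\geq L$. Let $S_0$ be the union of the balls of radius $\frac1{10}$ centered at the points of $L\Z^d\cap B_R$. The integral in \eqref{eq:sparse}, taken over $S_0$, is at most $C(1+R^{2s}L^{-d})\leq C$. Also, $|S_0\cap B_\rho(z)|$ is at most $C\min\{\rho^d,1\}$ for $\rho\leq L$, and at most $C(\min\{\rho,R\}/L)^d$ for $\rho\geq L$. So $S_0$ satisfies \eqref{eq:sparse}.

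The sphere $|\xi|^2=\frac34$ contains $r_d(n)$ points of $\frac{2\pi}L\Z^d$, where $r_d(n)$ is the number of representations of $n$ as a sum of $d$ squares. The balls of radius $\frac1{2R}$ around these points are disjoint, and $|\widehat{\one_{S_0}}|\geq\frac12|S_0|$ on them. Since $|S_0|\asymp(R/L)^d$,
\[
\int_{S_0}\cJ*\one_{S_0}\geq c\,r_d(n)R^{s-d}|S_0|^2\geq c\,r_d(n)\,n^{\frac d{4p}-\frac d2}|S_0|.
\]
The factor $r_d(n)n^{\frac d{4p}-\frac d2}$ is unbounded. If $d\geq5$, then $p<d/4$, and counting lattice points in balls gives $r_d(n)\geq cn^{\frac d2-1}$ for infinitely many $n$. If $d=4$, then $p=1$, and Jacobi's formula gives $r_4(n)/n=8\sum_{m|n}1/m$ for odd $n$. Hence we can choose $n$ so that
\[
\mathcal F(b)=\int b\,(\cJ*b)-2M\int b
\]
is positive at $b=\one_{S_0}$. As $\cJ$ is continuous, $\mathcal F$ attains its maximum on the weak-$*$ compact set $\{0\leq b\leq\one_{S_0}\}$, at some $b\neq0$. Comparing $b$ with $(1-\e\one_E)b$ and letting $\e\to0$ gives $\int_Eb\,(\cJ*b-M)\geq0$ for every measurable $E$. Thus $\cJ*b\geq M$ on $\{b>0\}$, after changing $b$ on a null set.
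\end{proof}

\subsection{The amplitude and the kernel}
Choose $t_0<t_1<\cdots$ with $t_{k+1}-t_k\geq10$ and $t_k=k^2\log^2k$ for large $k$. Let
\[
I_k=\big[\tfrac{t_{k-1}+t_k}2,\tfrac{t_k+t_{k+1}}2\big),\qquad T_k=\dist(t_k,\partial I_k)\asymp k\log^2k,\qquad\sigma_0=\pi-\arctan2.
\]
Let $a>0$ be continuous on $[t_0,\infty)$, with $-a'/a=k+\nu$ for $|t-t_k|<\sigma_0$ and $-a'/a=\tau_k$ on $(t_k+\sigma_0,t_{k+1}-\sigma_0)$. Then $a$ is log-concave and decays faster than any exponential. With $B_k=e^{(k+\nu)t_k}a(t_k)$ and $E(\sigma)=\min\{1,e^{(\sigma_0-|\sigma|)/2}\}$,
\begin{equation}\label{eq:E}
e^{(k+\nu)t}a(t)\leq B_kE(t-t_k),\quad\text{with equality on }I_k,\qquad\int_\R E(\sigma)e^{-i\sigma}d\sigma=0.
\end{equation}
Indeed, the last integral equals $\frac25(\sin\sigma_0+2\cos\sigma_0)$.

In what follows, $l$ always denotes the index such that $t\in[t_l,t_{l+1})$. Put
\[
\beta_t(\sigma)=e^{-\tau_l\sigma}\frac{a(t-\sigma)}{a(t)}.
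\]
The definition of $a$ shows that $\beta_t\leq C$, that $\beta_t(\sigma)\geq e^{-|\sigma|/2}$ for $|\sigma|\leq1$, and that $\beta_t(\pm\sigma)e^{-\sigma/2}$ is nonincreasing in $\sigma>0$. As in \cite{Sa,JK}, we subtract a Taylor polynomial from the kernel:
\[
K_l(\sigma,\vartheta)=e^{\tau_l\sigma}\Big(K(\sigma,\vartheta)-\sum_{j\leq l}Z_j(\vartheta)e^{-(j+\nu)\sigma}\Big).
\]
For $g$ supported in $\{t\geq t_0\}$ with $|g|\leq Ca$, define
\[
\cK g(t,\theta)=a(t)\iint K_l(\sigma,\vartheta)\,\beta_t(\sigma)\,\frac ga(t-\sigma,\theta')\,d\sigma\,d\theta'.
\]
As a function of $\theta'$, $Z_j$ is the restriction of a homogeneous polynomial of degree $j$. Therefore $\cK g=K*g$ provided that
\begin{equation}\label{eq:moments}
\langle g,\mathsf p\rangle:=\iint e^{\nu t}\,\mathsf p(e^t\theta)\,g(t,\theta)\,dt\,d\theta=0\quad\text{for every polynomial }\mathsf p\text{ on }\R^N.
\end{equation}

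We need two facts about $K_l$. The first is the bound
\begin{equation}\label{eq:Kbound}
|K_l|\leq CK\one_{\{|\sigma|\leq1/l\}}+Cl^{2\nu-1}(1+l\sin\vartheta)^{-\nu}\frac{e^{-|\sigma|/4}}{|\sigma|+1/l}.
\end{equation}
The second is that, if $\sigma\neq0$ is fixed and $l\vartheta_l\to|w|$, then
\begin{equation}\label{eq:Klimit}
l^{1-2\nu}K_l(\sigma,\vartheta_l)\to\frac{\cJ_0(w)}{2\sinh(\sigma/2)}.
\end{equation}
To see this, note that
\[
K_l=\begin{cases}\sum_{j>l}Z_je^{-|j-l-\frac12||\sigma|},&\sigma>0,\\[3pt]
-\sum_{j\leq l}Z_je^{-|j-l-\frac12||\sigma|}+\sum_{j\geq0}Z_je^{-(j+\nu+\tau_l)|\sigma|},&\sigma<0,\end{cases}
\]
and that \eqref{eq:geg} gives $|Z_j|\leq Cl^{2\nu-1}(1+l\sin\vartheta)^{-\nu}(1+|j-l|/l)^{2\nu-1}$. Summation yields \eqref{eq:Kbound} for $|\sigma|>1/l$. For $|\sigma|\leq1/l$ it follows from the definition of $K_l$. Finally, \eqref{eq:Klimit} follows from the Mehler--Heine formula by dominated convergence in $j-l$.

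\subsection{The source}
Use the coordinates $\theta=(\sqrt{1-|y|^2}\,e^{i\phi},y)\in\mathbb C\times\R^d$, in which $d\theta=dy\,d\phi$. Let $m_k=\lfloor k/2\rfloor$. Let $y_k=k^{-1/2}e_1$ for odd $k$ and $y_k=k^{-1/2}e_2$ for even $k$. Given $M$ and $b$ as in Lemma \ref{l:profile}, with $S\subset B_{\log k}$, set
\[
b_k(y)=b(k(y-y_k)),\qquad S_k=\{b_k>0\},\qquad g_k^c=a(t)\one_{I_k}(t)\,b_k(y)\,e^{i(m_k\phi-t)}.
\]
For $y'\in S_k$ we have $K\leq C(|\sigma|+|\phi-\phi'|+|y-y'|)^{-2\nu}$, with $\phi-\phi'$ taken in $[-\pi,\pi]$. Integrating first in $\sigma$ and $\phi'$ and using \eqref{eq:sparse}, we get
\begin{equation}\label{eq:local}
\sup_\theta\iint K(\sigma,\vartheta)\one_{S_k}(y')\,d\sigma\,d\theta'\leq Ck^{-2s}.
\end{equation}
Next, $\sin\vartheta\asymp\min_\pm|\theta\pm\theta'|$. So for $y\in S_k$ and $y'\in S_k\cup S_{k\pm1}$ we have $\sin\vartheta\geq c\dist(\phi-\phi',\pi\Z)$. By the choice of $y_k$, we also have
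\begin{equation}\label{eq:far}
\sin\vartheta\geq ck^{-1/2}\qquad\text{if }y'\in S_{k\pm1},\ \text{ or if }y'\in S_k\text{ and }\cos(\phi-\phi')\leq0.
\end{equation}
By rotation invariance we can write $\cK g_k^c=a(t)A_k(t,y)e^{i(m_k\phi-t)}$.

\begin{Lemma}\label{l:response}
There is $c_0>0$ such that, for fixed $M$ and $b$ and all sufficiently large $k$, $\Im A_k\geq c_0Mk^{-2s}$ on $I_k\times S_k$.
\end{Lemma}

\begin{proof}
Here $l\in\{k-1,k\}$. Put $y=y_k+z/k$, $y'=y_k+z'/k$ and $\phi'-\phi=x/k$. Since $K_l$ is real and even in $x$,
\[
k^{2s}\Im A_k=\int_{t-\sigma\in I_k}\int_{|x|<k\pi}\int k^{1-2\nu}K_l(\sigma,\vartheta)\,\beta_t(\sigma)\sin\sigma\,\cos\frac{m_kx}k\,b(z')\,dz'\,dx\,d\sigma.
\]
By \eqref{eq:Kbound} and \eqref{eq:local}, the region $|\sigma|\leq1/l$ contributes $O(1/k)$. By \eqref{eq:Kbound} and \eqref{eq:far}, the rest of the region $|x|\geq k\pi/2$ contributes $O(k^{(1-\nu)/2})$. Elsewhere the integrand is dominated by $Ce^{-|\sigma|/4}(1+|x|)^{-\nu}b(z')$. Moreover $k\vartheta\to|(x,z-z')|$ locally uniformly. Since $\beta_t$ is bounded, \eqref{eq:Klimit} and dominated convergence give, uniformly for $t\in I_k$ and $z\in S$,
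\[
k^{2s}\Im A_k=\Theta(t)\,(\cJ*b)(z)+o(1),\qquad\Theta(t)=\int_{t-\sigma\in I_k}\frac{\beta_t(\sigma)\sin\sigma}{2\sinh(\sigma/2)}\,d\sigma.
\]
It remains to bound $\Theta$ from below. We have $\Theta=\sum_\pm\int_0^{X_\pm}D_\pm(\sigma)\sin\sigma\,d\sigma$, where $X_++X_-=|I_k|$ and
\[
D_\pm(\sigma)=\frac{\beta_t(\pm\sigma)e^{-\sigma/2}}{1-e^{-\sigma}}
\]
is positive and decreasing. So both integrals are nonnegative. One of the $X_\pm$ exceeds $2\pi$, and the corresponding integral is at least $\int_0^\pi(D_\pm(\sigma)-D_\pm(\sigma+\pi))\sin\sigma\,d\sigma$. For $\sigma\leq\frac12$ we have $D_\pm(\sigma+\pi)\leq\frac12D_\pm(\sigma)$ and $D_\pm(\sigma)\geq c$. Hence $\Theta\geq c>0$.
\end{proof}

From now on, the profile $b$ used in $g_k^c$ is that of Lemma \ref{l:profile} with $M=M_k$. We let $M_k\to\infty$ so slowly that, for all $k\geq k_0$, the conclusion of Lemma \ref{l:response} holds, $S\subset B_{\log k}$, and $|S|\geq1/k$.

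We next pass to a real source which vanishes near the zeros of its response. For $\alpha\in\R$ put
\[
F_\alpha(x)=\one_{\{|\cos(x+\alpha)|\geq1/2\}}\big(c_1\cos\alpha\,\cos(x+\alpha)+c_2\sin\alpha\,\sin(x+\alpha)\big),
\]
where $\pi/c_1$ and $\pi/c_2$ are the integrals of $\cos^2$ and $\sin^2$ over $\{|\cos|\geq\frac12\}\cap[0,2\pi]$. The first harmonic of $F_\alpha$ is $\cos x$, and $F_\alpha(x+\pi)=-F_\alpha(x)$. So $F_\alpha(x)-\cos x$ contains only frequencies $n$ with $|n|\geq3$. With $\alpha=\arg A_k(t,y)$, define
\begin{gather*}
g_k=a(t)\one_{I_k}(t)\,b_k(y)\,F_\alpha(m_k\phi-t),\\
\Gamma_k=\big\{t\in I_k,\ y\in S_k,\ |\cos(m_k\phi-t+\alpha)|\geq\tfrac12\big\}.
\end{gather*}
Put $g_k=0$ for $k<k_0$. Then $|g_k|\leq Ca\one_{\Gamma_k}$, and $g_k'=g_k-\Re g_k^c$ contains only the frequencies $nm_k$ in $\phi$, with $|n|\geq3$.

\begin{Lemma}\label{l:lower}
For large $k$ we have $\big|\cK\sum_jg_j\big|\geq\big(\frac{c_0}2M_k-C\big)k^{-2s}a(t)$ on $\Gamma_k$.
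\end{Lemma}

\begin{proof}
By Lemma \ref{l:response}, $|\cK\Re g_k^c|\geq\frac{c_0}2M_kk^{-2s}a(t)$ on $\Gamma_k$. We show that all other terms are $O(k^{-2s}a(t))$. Write $\{l,l+1\}=\{k,k'\}$.

The terms $g_j$ with $j\neq k,k'$ involve only $|\sigma|\geq k$. By \eqref{eq:Kbound} they contribute $O(k^{2\nu}e^{-k/4}a(t))$ in total. By \eqref{eq:Kbound}, \eqref{eq:local} and \eqref{eq:far},
\[
|\cK g_{k'}^c|\leq Ck^{-2s}a(t)\big(1+k^{(1-\nu)/2}\log^{d+1}k\big)\leq Ck^{-2s}a(t).
\]

It remains to consider $g_j'$ for $j\in\{k,k'\}$. Since $3m_j>l$, the subtracted terms annihilate $g_j'$, and $\cK g_j'=K*g_j'$. The region $|\sigma|\leq1/k$ is handled by \eqref{eq:local}. For $|\sigma|\geq1/k$, write $K=c_{N,s}(X-Y\cos\psi)^{-\nu}$ with $\psi=\phi-\phi'$. Here $0\leq Y\leq2$ and $X-Y\cos\psi\geq2(\cosh\sigma-1)$ for real $\psi$. Since $\cosh(0.9\sigma)-1\leq0.81(\cosh\sigma-1)$, we have
\[
\Re(X-Y\cos\psi)\geq0.19\,(X-Y\cos\Re\psi)\qquad\text{for }|\Im\psi|\leq0.9|\sigma|.
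\]
Shifting the contour shows that the Fourier coefficients of $K$ in $\psi$ satisfy $|\widehat K(n)|\leq Ce^{-0.9|n||\sigma|}\widehat K(0)$. Therefore, for $|\sigma|\geq1/k$,
\[
\Big|\int Kg_j'(t-\sigma,\theta')\,d\phi'\Big|\leq Ce^{-2.7m_j|\sigma|}a(t-\sigma)\,b_j(y')\int K\,d\phi'.
\]
Now $2.7m_j\geq\tau_l$ and $a(t-\sigma)\leq Ce^{\tau_l|\sigma|}a(t)$, so \eqref{eq:local} applies again.
\end{proof}

\subsection{Correction of the moments}
Let $E_k=\Gamma_k\cap\{t_k\leq t\leq t_k+1\}$ for $k\geq k_0$, so that $|E_k|\geq ck^{-d-1}$. For $0\leq k<k_0$ let $E_k=[t_k,t_k+1]\times\SN$.

\begin{Lemma}\label{l:moments}
There are real functions $e_k$ with $|e_k|\leq\e_ka\one_{E_k}$, where $\e_k\leq e^{-k}$ for large $k$, such that $g=\sum_k(g_k-e_k)$ satisfies \eqref{eq:moments}.
\end{Lemma}

\begin{proof}
We argue by induction. Suppose that $g^{(k)}=\sum_jg_j-\sum_{j<k}e_j$ annihilates all polynomials of degree less than $k$. Let $\mathsf p$ be a real polynomial of degree at most $k$, and let $\mathsf p_k$ be its homogeneous part of degree $k$. Then $\langle g^{(k)},\mathsf p\rangle=\langle g^{(k)},\mathsf p_k\rangle$.

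Let $k$ be large. The term $g_k'$ does not contribute, because $3m_k>k$. In $\langle g_k^c,\mathsf p_k\rangle$, the integral in $t$ is $B_k\int_{I_k}E(t-t_k)e^{-it}dt$, which is $O(B_ke^{-T_k/2})$ by \eqref{eq:E}. All remaining terms are supported outside $I_k$. Using \eqref{eq:E} once more,
\[
|\langle g^{(k)},\mathsf p\rangle|\leq C\big(1+\max_{j<k}\e_j\big)B_ke^{-T_k/2}\sup_{\SN}|\mathsf p_k|.
\]
Chebyshev's bound for the leading coefficient gives $e^{kt_k}\sup_{\SN}|\mathsf p_k|\leq2^k\sup_{|x|\leq e^{t_k}}|\mathsf p|$. The Remez inequality \cite{BG} states that $\sup_B|\mathsf p|\leq(4N|B|/|U|)^k\sup_U|\mathsf p|$ for every measurable subset $U$ of a ball $B\subset\R^N$. We apply it with $B=\{|x|\leq e^{t_k+1}\}$, taking for $U$ the image under $(t,\theta)\mapsto e^t\theta$ of the part of $E_k$ where $|\mathsf p(e^t\theta)|$ is at most twice its mean. Since $e^{\nu t}a(t)\geq e^{-k}e^{\nu t_k}a(t_k)$ on $E_k$, we obtain
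\[
|\langle g^{(k)},\mathsf p\rangle|\leq\e_k\iint_{E_k}e^{\nu t}|\mathsf p(e^t\theta)|\,a\,dt\,d\theta,\qquad\e_k=e^{Ck\log k-T_k/2}\big(1+\max_{j<k}\e_j\big).
\]
For the finitely many remaining $k$, the same inequality holds with some finite $\e_k$. By the Hahn--Banach theorem there is a real $e_k$ with $|e_k|\leq\e_ka\one_{E_k}$ and $\langle e_k,\mathsf p\rangle=\langle g^{(k)},\mathsf p\rangle$ whenever $\deg\mathsf p\leq k$. This completes the induction.

Since $T_k\asymp k\log^2k$, the $\e_k$ are bounded, and then $\e_k\leq e^{-k}$ for large $k$. Each $e_k$ annihilates the polynomials of degree less than $k$, so $g$ satisfies \eqref{eq:moments}.
\end{proof}

\subsection{Conclusion}
Let $v=K*g=\cK g$. Since $g\in L^2$, we have $v\in\cH^s$, so the corresponding real function $u$ belongs to $\D$. By \eqref{eq:Kbound}, $|v|\leq Cl^{2\nu}a(t)$. Hence $u(x)=O(|x|^n)$ for every $n$.

Again by \eqref{eq:Kbound}, $|\cK\sum_je_j|\leq Ck^{2\nu}e^{-k/4}a(t)$ on $I_k$. So Lemma \ref{l:lower} gives $|v|\geq cM_kk^{-2s}a$ on $\Gamma_k$ for large $k$; in particular $u\not\equiv0$. For large $t$, the source $g$ vanishes outside $\bigcup_k\Gamma_k$. Define $W=g/v$ on $\Gamma_k$ for large $k$, and $W=0$ elsewhere. Then $Pv=Wv$ for large $t$, and
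\begin{equation}\label{eq:W}
|W|\leq CM_k^{-1}k^{2s}\one_{S_k}(y)\qquad\text{for }t\in I_k.
\end{equation}
Since $k^2\leq t$ on $I_k$, the corresponding potential satisfies $|V(x)|\leq C|x|^{-2s}|\log|x||^s$.

For $x=e^{-t}\theta$, the integral in \eqref{eq:kato} is a constant multiple of
\[
\iint_{t'>\log(1/r)}e^{\nu(t-t')}K(t-t',\vartheta)\,|W(t',\theta')|\,dt'\,d\theta'.
\]
The region $|t-t'|\leq1$ meets at most two intervals $I_k$. By \eqref{eq:local} and \eqref{eq:W} it contributes $O(M_k^{-1})$, where $k\to\infty$ as $r\to0$. On the remaining region the kernel is bounded, so its contribution is at most a tail of
\[
C\iint|W|\leq C\sum_k|I_k|\,k^{2s-d}\log^dk\leq C\sum_kk^{1+2s-d}\log^{d+2}k.
\]
This series converges because $d>2+2s$. This proves \eqref{eq:kato}.

Finally, consider a ball of radius $\rho\leq1$ in the cylinder which meets $\{t\in I_k\}$. By \eqref{eq:sparse} and \eqref{eq:W}, the integral of $|W|^p$ over its intersection with $\{t\in I_k\}$ is at most
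\[
CM_k^{-p}k^{2sp}\rho^2k^{-d}(k\rho)^{d-2sp}=CM_k^{-p}\rho^{N-2sp}.
\]
Hence $[V_r]_p\to0$ when $p>1$.\qed

\begin{thebibliography}{99}

\bibitem{BBCRV} J. A. Barcel\'o, J. M. Bennett, A. Carbery, A. Ruiz, M. C. Vilela, {\it Some special solutions of the Schr\"odinger equation}, Indiana Univ. Math. J. 56 (2007), 1581--1593.

\bibitem{BG} Yu. A. Brudnyi, M. I. Ganzburg, {\it On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.

\bibitem{CS} S. Chanillo, E. Sawyer, {\it Unique continuation for $\Delta+v$ and the C. Fefferman--Phong class}, Trans. Amer. Math. Soc. 318 (1990), 275--300.

\bibitem{FF} M. M. Fall, V. Felli, {\it Unique continuation property and local asymptotics of solutions to fractional elliptic equations}, Comm. Partial Differential Equations 39 (2014), 354--397.

\bibitem{GR} M.-\'A. Garc\'ia-Ferrero, A. R\"uland, {\it Strong unique continuation for the higher order fractional Laplacian}, Math. Eng. 1 (2019), 715--774; arXiv:1902.09851.

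\bibitem{GRSU} T. Ghosh, A. R\"uland, M. Salo, G. Uhlmann, {\it Uniqueness and reconstruction for the fractional Calder\'on problem with a single measurement}, J. Funct. Anal. 279 (2020), 108505.

\bibitem{J} D. Jerison, {\it Carleman inequalities for the Dirac and Laplace operators and unique continuation}, Adv. Math. 62 (1986), 118--134.

\bibitem{JK} D. Jerison, C. E. Kenig, {\it Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. (2) 121 (1985), 463--494.

\bibitem{KS} D. Kinzebulatov, L. Shartser, {\it Schr\"odinger operators and unique continuation. Towards an optimal result}, arXiv:0902.0423.

\bibitem{K} V. A. Kondrat'ev, {\it Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. 16 (1967), 209--292.

\bibitem{LR} R. Luc\`a, K. M. Rogers, {\it Average decay of the Fourier transform of measures with applications}, J. Eur. Math. Soc. 21 (2019), 465--506.

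\bibitem{P} H. Prasad, {\it Strong unique continuation for fractional Schr\"odinger operators}, arXiv:2608.30232 (2026).

\bibitem{R} A. R\"uland, {\it Unique continuation for fractional Schr\"odinger equations with rough potentials}, Comm. Partial Differential Equations 40 (2015), 77--114.

\bibitem{Sa} E. Sawyer, {\it Unique continuation for Schr\"odinger operators in dimension three or less}, Ann. Inst. Fourier 34 (1984), no. 3, 189--200.

\bibitem{SW} E. Sawyer, R. L. Wheeden, {\it Weighted inequalities for fractional integrals on Euclidean and homogeneous spaces}, Amer. J. Math. 114 (1992), 813--874.

\bibitem{Seo} I. Seo, {\it Carleman inequalities for fractional Laplacians and unique continuation}, Taiwanese J. Math. 19 (2015), 1533--1540.

\bibitem{Si} B. Simon, {\it Schr\"odinger semigroups}, Bull. Amer. Math. Soc. (N.S.) 7 (1982), 447--526.

\bibitem{So} C. D. Sogge, {\it Localized $L^p$-estimates of eigenfunctions: a note on an article of Hezari and Rivi\`ere}, Adv. Math. 289 (2016), 384--396; arXiv:1503.07238.

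\bibitem{Sz} G. Szeg\H{o}, {\it Orthogonal polynomials}, 4th ed., Amer. Math. Soc., Providence, 1975.

\bibitem{W} T. H. Wolff, {\it Unique continuation for $|\Delta u|\leq V|\nabla u|$ and related problems}, Rev. Mat. Iberoamericana 6 (1990), 155--200.

\bibitem{Y} D. Yafaev, {\it Sharp constants in the Hardy--Rellich inequalities}, J. Funct. Anal. 168 (1999), 121--144.

\end{thebibliography}
\end{document}
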